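\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Smoothness of the density of states\\ of the two-dimensional Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We prove that the density of states of the Anderson model on $\Z^2$ with a
  Gaussian potential is infinitely differentiable at every energy and for
  every strength of the disorder.  The averaged Green function decays faster
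  than any power of the distance, uniformly up to the real axis.  The same
  holds for a class of analytic single-site distributions.
  The results are obtained by moving the potential into the complex plane,
  where the evolution is subunitary.  In two dimensions this succeeds if the
  particle does not travel at a positive speed.
  We therefore also prove that there is no ballistic transport, in any
  dimension and at any disorder: the probability of covering a distance
  proportional to the time decays faster than any power of the time.
\end{abstract}

\section{Introduction}

The Anderson model \cite{And} describes a particle hopping on $\Z^d$ in a
potential whose values at different sites are independent and identically
distributed.  Its simplest observable is the density of states $\rho$.  If
$H$ is the Hamiltonian and $\Ex$ the average over the disorder, then
\begin{equation}
  \label{eq:dos}
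  \int e^{-itE}\rho(E)\ud E = \Ex\langle\delta_0,e^{-itH}\delta_0\rangle .
\end{equation}
For a well-behaved single-site distribution, $\rho$ has long been expected to
be smooth at all energies, whatever the nature of the eigenfunctions
\cite{ET}.  Wegner \cite{Weg} showed that it is bounded.

Smoothness is known in one dimension \cite{ST,CK} and on strips \cite{KS}.  In
higher dimensions it was proved at large disorder or large energy
\cite{CFS,BCKP}, and later by Dolai, Krishna and Mallick \cite{DKM} wherever
fractional moments of the Green function decay exponentially.  The Cauchy
distribution is exactly solvable \cite{Llo}.  There are also results for
distributions close to it on the Bethe lattice \cite{AK} and for band matrices
of large width \cite{DPS,DL}.  None of these covers a weak Gaussian potential
on $\Z^2$ in the bulk of the spectrum, where we are not aware of a proof even
that $\rho$ is continuous.  The related problem of the decay of the averaged
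Green function was studied in \cite{Poi} with an infrared cutoff.

In the present paper we settle the question for Gaussian potentials in two
dimensions.  The starting point is an idea that Berkolaiko, Harrison and Wilson
\cite{BHW} applied to the vacuum energy of a quantum graph.  They rotate a
contour of integration so that a unitary evolution becomes a contraction.  A
whole sum over paths is then estimated by one operator norm, and the resulting
convergence is fast enough to permit any number of differentiations.  We do the
same with the integrals over the potential in (\ref{eq:dos}).  Complex
potentials were used in \cite{ET,CFS} together with termwise estimates of the
path expansion, which is what restricts those works to large disorder or
energy.  Here the paths are never separated.  The price is that contours must
be moved at all the sites that the particle can reach.  Following McBryan and
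Spencer \cite{MS}, we keep this price polynomial by a shift that decreases as
$1/|x|$.

The gain from the shift is governed by the speed of the particle, and to get
every derivative of $\rho$ we need this speed to vanish.  Ballistic motion is
excluded when the spectrum is pure point \cite{Sim}, and at weak disorder
diffusion has been established up to times that are an inverse power of the
coupling \cite{ESY,BDH}.  We need a statement at fixed disorder, for all times,
and with a small probability of exceptions.  We prove it in every dimension.
To our knowledge it is new for $d\ge2$.  Localization is neither used nor
proved.

Section~\ref{sec:model} describes the model, and Section~\ref{sec:examples}
gives two examples of the contour shift.  In Section~\ref{sec:complex} we state
the two theorems and deduce the smoothness of $\rho$ from the bound on
transport.  That bound is proved in Section~\ref{sec:transport}.

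\section{The Anderson model}
\label{sec:model}

The Hamiltonian acts on $\ell^2(\Z^d)$ by
\[
  H=\Delta+V,\qquad (\Delta\psi)(x)=\sum_{y\sim x}\psi(y),\qquad
  (V\psi)(x)=V_x\psi(x),
\]
where $y\sim x$ means that the sites are neighbours.  The $V_x$ are independent
and have a common density $p$.  We use two assumptions.
\begin{itemize}
\item[(A1)] The density $p$ is continuous, bounded and strictly positive, and
  has a finite fourth moment.
\item[(A2)] It extends holomorphically to a strip $|\im v|<\gamma_0$, where it
  tends to zero uniformly as $|\re v|\to\infty$, and
  \[
    \int_\R \frac{|p(v-i\gamma)|^2}{p(v)}\ud v\le e^{C\gamma^2},
    \qquad 0\le\gamma<\gamma_0 .
  \]
\end{itemize}
A Gaussian of any variance $\lambda^2>0$ satisfies both, with
$C=\lambda^{-2}$.

We write $U(t)=e^{-itH}$ and $G(z)=(H-z)^{-1}$, with kernels $U(t;x,y)$ and
$G(z;x,y)$.  Both operators equal their transposes.  For $z=E+i\eta$ with
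$\eta>0$ we have $G(z)=i\int_0^\infty e^{izt}U(t)\ud t$.  So, in the
Hilbert--Schmidt norm,
\begin{equation}
  \label{eq:plancherel}
  \int_0^\infty e^{-2\eta t}\|BU(t)A\|_{\rm HS}^2\ud t
  =\frac1{2\pi}\int_\R\|BG(E+i\eta)A\|_{\rm HS}^2\ud E .
\end{equation}

Let $X$ be the first coordinate.  The anti-Hermitian part of
$e^{X}He^{-X}$ has norm $2\sinh1<3$.  This gives the finite speed bound
\cite{CT}
\begin{equation}
  \label{eq:speed}
  \|e^{\pm X}U(t)e^{\mp X}\|\le e^{3|t|},
\end{equation}
for every real potential and likewise for the other coordinates.

The dependence of $G$ on a single $V_x$ is explicit.  Let $\hat G$ be the
resolvent with the site $x$ deleted, extended by zero.  By the Schur complement
formula,
\begin{equation}
  \label{eq:schur}
  G=\hat G+\frac{\phi\phi^T}{V_x-\Sigma},\qquad
  \phi=\delta_x-\hat G\Delta\delta_x,\qquad
  \Sigma=z+\sum_{y,y'\sim x}\hat G(y,y') .
\end{equation}
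Neither $\phi$ nor $\Sigma$ depends on $V_x$.  The formula remains true, with
$\im\Sigma>0$, if finitely many values of the potential lie in the lower
half-plane.  For a real potential $\im\Sigma=\eta\|\phi\|^2$.

Finally we need the a priori bound of Aizenman and Molchanov \cite{AM}, see
also \cite[Chapter~8]{AW}.  Let $G$ be the resolvent of a self-adjoint operator
plus a potential whose values at $y$ and $y'$ are independent with density $p$.
Then the average over these values satisfies
\begin{equation}
  \label{eq:apriori}
  \Ex_{y,y'}|G(z;y,y')|^{1/2}\le C ,
\end{equation}
where $C$ depends only on $\|p\|_\infty$.

\section{Two simple examples}
\label{sec:examples}

\subsection{Cauchy potential}

As a function of $V_x$, the operator $U(t)$ with $t>0$ is holomorphic and of
norm at most one in the lower half-plane.  If
$p(v)=\lambda/\pi(v^2+\lambda^2)$, each integral can be closed there and
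evaluated at the pole $V_x=-i\lambda$.  The result is Lloyd's formula
\cite{Llo},
\[
  \Ex\,U(t)=e^{-\lambda t}e^{-it\Delta},
\]
and $\rho$ is analytic in every dimension.

\subsection{Gaussian potential with a uniform shift}

A Gaussian has no pole, and moving one contour down by $\gamma$ multiplies the
modulus of the density by $e^{\gamma^2/2\lambda^2}$.  By (\ref{eq:speed}) we may
compute $U(t;0,0)$ in a cube of $O(t^d)$ sites with an error $O(e^{-t})$.
Moving all the contours in the cube gives
\[
  |\Ex\,U(t;0,0)|\le\exp\left(C\lambda^{-2}\gamma^2t^d-\gamma t\right)+Ce^{-t}.
\]
For $d=1$ and small $\gamma$ this is exponential decay.  For $d=2$ the best
choice of $\gamma$ gives only a constant.

\section{The density of states via complex potentials}
\label{sec:complex}

\subsection{Formal calculation}

Let $d=2$ and shift $V_x$ by $-ic/|x|$ for $1\le|x|\le t$.  The sum of the
squared shifts is of order $c^2\log t$, so the cost is a factor
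$t^{Cc^2/\lambda^2}$.  A particle whose speed is at most $u$ feels at time $s$
an absorption of at least $c/us$, and its amplitude is reduced by $t^{-c/u}$.
Optimizing in $c$ we expect decay with an exponent proportional to
$\lambda^2/u^2$.  With the speed given by (\ref{eq:speed}) this is useless at
small $\lambda$.  If $u$ can be taken arbitrarily small, the decay is faster
than any power.

\subsection{Decay of the averaged propagator}

\begin{theorem}
  \label{thm:dos}
  Let $d=2$ and assume (A1) and (A2).  For every $\alpha>0$,
  \begin{equation}
    \label{eq:decay}
    |\Ex\,U(t;x,0)|\le C_\alpha(1+|t|+|x|)^{-\alpha}.
  \end{equation}
  The density of states is $C^\infty$ on $\R$, with all derivatives bounded.
  For every $k\ge0$,
  \begin{equation}
    \label{eq:green}
    \sup_{\im z>0}\left|\partial_z^k\,\Ex\,G(z;x,0)\right|
    \le C_{k,\alpha}(1+|x|)^{-\alpha}.
  \end{equation}
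\end{theorem}

The proof rests on the following result, which is established in
Section~\ref{sec:transport}.

\begin{theorem}
  \label{thm:transport}
  Let $d\ge1$ and assume (A1).  For all $\delta,\alpha>0$ and $T\ge1$,
  \[
    \sup_{0\le s\le T}\ \Ex\sum_{|x|>\delta T}|U(s;x,0)|^2
    \le C_{\delta,\alpha}T^{-\alpha}.
  \]
\end{theorem}

\begin{remark}
  Together with (\ref{eq:speed}), Theorem~\ref{thm:transport} shows that the
  averaged mean square displacement is $o(t^2)$.  That statement alone would
  not suffice below, because we need the bound simultaneously for a polynomial
  number of initial sites.
\end{remark}

\begin{proof}[Proof of (\ref{eq:decay})]
  By complex conjugation and (\ref{eq:speed}) it is enough to prove
  $|\Ex\,U(t;x,0)|\le C_\alpha t^{-\alpha}$ for large positive $t$, uniformly
  in $x$.  Put
  \[
    \gamma(y)=(t^{1/2}+|y|)^{-1}\quad\text{for }|y|\le t,\qquad
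    \gamma(y)=0\quad\text{otherwise},
  \]
  and let $W(s)=e^{-is(H-i\gamma)}$, which is a contraction for $s\ge0$.  We
  move the contour of each $V_y$ to $\R-i\gamma(y)$ and obtain
  \[
    \Ex\,U(t;x,0)=\Ex\Big[W(t;x,0)\prod_y\frac{p(V_y-i\gamma(y))}{p(V_y)}\Big].
  \]
  In two dimensions $\sum_y\gamma(y)^2\le C\log t$.  So (A2) and the
  Cauchy--Schwarz inequality give
  \begin{equation}
    \label{eq:shift}
    |\Ex\,U(t;x,0)|^2\le t^{C_0}\,h(t),\qquad h(s)=\Ex\|W(s)\delta_0\|^2,
  \end{equation}
  where $C_0$ depends only on $p$.

  We next show that the damped evolution is also slow.  Fix an integer $m\ge2$
  and set $\ell=t^{1/4}$ and $\delta=m^{-2}$.  Let $P_r$ be the projection onto
  $\{|y|\le r\}$, and define
  \[
    e_j=\sup\big(\Ex\|(1-P_{r+j\delta\ell})W(s)P_r\|^2\big)^{1/2},
  \]
  with the supremum over $0\le s\le\ell$ and $r\ge0$ with
  $r+j\delta\ell\le t$.  Let $e_*$ be the same quantity for $j=1$ with $U$ in
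  place of $W$.  Bounding the operator norm by the Hilbert--Schmidt norm, we see
  from Theorem~\ref{thm:transport} that $e_*$ decays faster than any power of
  $t$.  In the identity
  \[
    W(s)=U(s)-\int_0^sW(s-s')\,\gamma\,U(s')\ud s'
  \]
  we insert $P_{r+\delta\ell}$ and its complement next to $\gamma$.  This gives
  $e_j\le e_*+t^{-1/4}(e_*+e_{j-1})$.  Since $e_0\le1$, it follows that
  $e_m\le C_mt^{-m/4}$.  Dividing a time $s\le t$ into steps of length at most
  $\ell$, we get
  \[
    \Ex\|(1-P_{(s+\ell)/m})W(s)\delta_0\|^2\le t^2e_m^2 .
  \]

  On the ball of radius $(s+\ell)/m$ we have
  $\gamma\ge(2t^{1/2}+s/m)^{-1}$.  Therefore
  \[
    h'(s)=-2\,\Ex\langle W(s)\delta_0,\gamma W(s)\delta_0\rangle
    \le-\frac{2\,(h(s)-t^2e_m^2)}{2t^{1/2}+s/m}.
  \]
  Integration yields
  \[
    h(t)\le t^2e_m^2+\left(1+\frac{t^{1/2}}{2m}\right)^{-2m}\le C_mt^{2-m/2}.
  \]
  Since $m$ is arbitrary, (\ref{eq:shift}) completes the proof.
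\end{proof}

\subsection{Derivatives of the density of states}

\begin{proof}[End of the proof of Theorem~\ref{thm:dos}]
  By (\ref{eq:decay}), the integrals
  \[
    \rho(E)=\frac1{2\pi}\int_\R e^{itE}\,\Ex\,U(t;0,0)\ud t,\qquad
    \Ex\,G(z;x,0)=i\int_0^\infty e^{izt}\,\Ex\,U(t;x,0)\ud t
  \]
  converge absolutely after any number of differentiations under the integral
  sign, uniformly in $E\in\R$ and in $\im z>0$.  The same bound gives
  (\ref{eq:green}).
\end{proof}

\section{Absence of ballistic transport}
\label{sec:transport}

We argue by contradiction.  If ballistic motion has polynomially small
probability, we can single out a front that advances at constant speed and
loses almost nothing.  Such a front is scattered by the disorder at a positive
rate, and nearly all the scattered waves must keep up with it.  By time
reversal symmetry the same sites then reflect a front coming from the opposite
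direction, and we show that this cannot happen.  The last mechanism is familiar
from the physics of weak localization \cite{Ber}.

It is convenient to work on the cylinder $\Z\times(\Z/n\Z)^{d-1}$, $n\ge3$.  No
constant will depend on $n$.  For a random operator $A$ put
\[
  \|A\|_2^2=n^{1-d}\,\Ex\tr A^*A .
\]
This norm is invariant under transposition and does not increase when $A$ is
multiplied by a contraction.  We write $\chi_{>b}$ and $\chi_{\le b}$ for the
projections onto $\{X>b\}$ and $\{X\le b\}$.  Let $\pi_t(k)$ be the sum of
$\Ex|U(t;x,0)|^2$ over the sites with $X=k$, and define
\[
  N(t,b)=\sum_{k}(k-b)_+\,\pi_t(k),\qquad b\in\R .
\]
This function is continuous, and it is convex and decreasing in $b$.  By
translation invariance and (\ref{eq:speed}), for $t,b\ge0$,
\begin{gather}
  \label{eq:crossing}
  \|\chi_{>a'}U(t)\chi_{\le a}\|_2^2
  =N(t,\lfloor a'\rfloor-\lfloor a\rfloor)\le N(t,a'-a-1),\\
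  \label{eq:trivial}
  N(t,b)\le e^{6t-2b},\qquad N(t,b)\le3t+1 .
\end{gather}
We shall prove that for all $\delta\in(0,1]$ and $\alpha>0$ there is a $T_1$
such that
\begin{equation}
  \label{eq:goal}
  N(t,\delta t)\le t^{-\alpha}\qquad\text{for all } t\ge T_1,\ n\ge3 .
\end{equation}
This implies Theorem~\ref{thm:transport}.  Indeed, $N(t,b)$ bounds the
probability of $X\ge b+1$.  The bound passes to $\Z^d$ by Fatou's lemma,
because the expansion of $U(t;x,0)$ in powers of $\Delta$ converges uniformly
in $n$.  On $\Z^d$ the $2d$ directions are equivalent, and times
$s\le T^{1/2}$ are covered by (\ref{eq:speed}).

\subsection{Resampling one site}

As in the inequality of Efron and Stein \cite{ES}, we measure the effect of a
site $x$ by replacing $V_x$ with an independent copy.  The resulting operators
are denoted by $H^x$, $U^x$ and $G^x$.  The difference
$D_x(\sigma)=U(\sigma)-U^x(\sigma)$ produces the wave scattered at $x$.  Let
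$\cP$ be a finite set of sites, and let $\cP^+$ consist of these sites and
their neighbours.  The first lemma says that if a wave rarely does something,
then so do the waves scattered from it.

\begin{lemma}
  \label{lem:resample}
  Let $A$ and $B$ be random operators that do not depend on the potential in
  $\cP$, with $\|A\|_2<\infty$ and $\|B\|\le1$.  Then, for $\sigma\ge0$,
  \[
    \sum_{x\in\cP}\|BD_x(\sigma)A\|_2^2
    \le C(1+\sigma)\,\|BU(\sigma)A\|_2
    \sup_{0\le s\le\sigma}\|\chi_{\cP^+}U(s)A\|_2 .
  \]
\end{lemma}

\begin{proof}
  Let $\langle\cdot,\cdot\rangle$ be the inner product of $\|\cdot\|_2$.  Put
  $F=BU(\sigma)A$, $Y(s)=U(s-\sigma)B^*F$ and $Y^x(s)=U^x(s)A$.  The operators
  $F$ and $BU^x(\sigma)A$ have the same law, so
  \[
    \|BD_x(\sigma)A\|_2^2=2\re\langle F,BD_x(\sigma)A\rangle
    =2\re\big(\langle Y(0),Y^x(0)\rangle
    -\langle Y(\sigma),Y^x(\sigma)\rangle\big).
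  \]
  Let $\Pi_x$ be the projection onto the site $x$.  Since
  $H(1-\Pi_x)-(1-\Pi_x)H^x=-[\Delta,\Pi_x]$,
  \[
    \Big|\frac{\mathrm d}{\mathrm ds}\langle Y,(1-\Pi_x)Y^x\rangle\Big|
    \le\sum_{y\sim x}\big(\|\Pi_yY\|_2\|\Pi_xY^x\|_2
    +\|\Pi_xY\|_2\|\Pi_yY^x\|_2\big).
  \]
  The remaining part $\langle Y,\Pi_xY^x\rangle$ is at most
  $\|\Pi_xY\|_2\|\Pi_xY^x\|_2$ in modulus at both endpoints.  Now
  $\|\Pi_yY^x(s)\|_2=\|\Pi_yU(s)A\|_2$ and $\|Y(s)\|_2\le\|F\|_2$.  We integrate
  in $s$, sum over $x$ and apply the Cauchy--Schwarz inequality.
\end{proof}

Time reversal symmetry enters through the next lemma.  For $\eta>0$ set
\[
  \cI(B,A)=\int_0^\infty e^{-2\eta\sigma}
  \sum_{x\in\cP}\|BD_x(\sigma)A\|_2^2\ud\sigma .
\]

\begin{lemma}
  \label{lem:reciprocity}
  If $\|A\|_2$ and $\|B\|_2$ are finite, then
  $\cI(B,A)^2\le\cI(B,B^T)\,\cI(A^T,A)$.
\end{lemma}

\begin{proof}
  By (\ref{eq:schur}), $G-G^x$ is a scalar multiple of $\phi\phi^T$.  Hence
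  \[
    \|B(G-G^x)A\|_{\rm HS}^2
    =\|B(G-G^x)B^T\|_{\rm HS}\,\|A^T(G-G^x)A\|_{\rm HS}.
  \]
  Use Plancherel's identity as in (\ref{eq:plancherel}), and the
  Cauchy--Schwarz inequality in $E$, $x$ and the potential.
\end{proof}

\subsection{A wave that carries current is scattered}

\begin{lemma}
  \label{lem:current}
  Let $x\sim y$, and let $\cB$ consist of $x$, $y$ and their neighbours.  Let
  $f\in\ell^2$ vanish on $\cB$ and not depend on the potential there.  Put
  $\psi=G(z)f$, where $\im z=\eta>0$.  For every $\eps>0$ there is a $C_\eps$,
  depending only on $\eps$, $p$ and $d$, such that
  \[
    \Ex\big|\im\overline{\psi(y)}\psi(x)\big|
    \le\eps\,\Ex\|\chi_\cB\psi\|^2
    +C_\eps\eta\,\Ex\big(\|(G-G^x)f\|^2+\|(G-G^y)f\|^2\big).
  \]
\end{lemma}

\begin{proof}
  We fix the potential outside $\cB$ and write $m=\Ex\|\chi_\cB\psi\|^2$.  For
  $S\subset\cB$ let $\psi_S$ be the vector $\psi$ computed with $V=-i$ on $S$.

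  \medskip\noindent\emph{Absorbing sites.}
  Let $x'\in\cB\setminus S$.  By (\ref{eq:schur}), as a function of $v=V_{x'}$
  every component $\psi_S(y')$ has the form $L(v)/(v-\Sigma)$ with $L$ affine.
  We have $|L(-i)|^2\le C\int_{-1}^1|L|^2$, and
  $|v-\Sigma|\le\sqrt2\,|i+\Sigma|$ for $|v|\le1$.  Since $p$ is bounded below
  on $[-1,1]$,
  \begin{equation}
    \label{eq:absorb}
    |\psi_{S\cup\{x'\}}(y')|^2\le C\,\Ex_{x'}|\psi_S(y')|^2 .
  \end{equation}
  In particular $\Ex\|\chi_\cB\psi_S\|^2\le Cm$ for every $S$.

  \medskip\noindent\emph{One site.}
  We claim that for every $\eps'>0$
  \begin{equation}
    \label{eq:onesite}
    \Ex|\psi_{\{x\}}(x)|^2\le\eps'm+C_{\eps'}\eta\,\Ex\|(G-G^x)f\|^2 .
  \end{equation}
  The equation at $x$ reads
  $(z+i)\psi_{\{x\}}(x)=\sum_{y'\sim x}\psi_{\{x\}}(y')$, so the left side is at
  most $Cm/|z|^2$.  We may therefore assume that $|z|\le C_{\eps'}$.

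  Take $\phi$ and $\Sigma$ from (\ref{eq:schur}) and put $a=\phi^Tf$.  Then
  $|\psi_{\{x\}}(x)|=|a|/|i+\Sigma|\le|a|$.  The average of
  $\eta\|(G-G^x)f\|^2$ over $V_x$ and its copy is
  \[
    |a|^2\iint\frac{(v-v')^2\im\Sigma}{|v-\Sigma|^2|v'-\Sigma|^2}\,
    p(v)p(v')\ud v\ud v' .
  \]
  If $|\Sigma|\le R$, this is at least $c_R|a|^2$, as is seen by restricting to
  $|v-\re\Sigma|\le1$ and $2\le|v'-\re\Sigma|\le3$.

  It remains to treat the event $\mathcal F=\{|\Sigma|>R\}$.  By
  (\ref{eq:apriori}) its probability is uniformly small for large $R$.  Put
  $g=\psi_{\{x\}}-\psi_\cB$.  It solves the equation with $V_x=-i$ and source
  $-\sum_{y'\in\cB\setminus\{x\}}(V_{y'}+i)\psi_\cB(y')\delta_{y'}$.  Pairing
  this equation with $g$ and taking imaginary parts gives
  \[
    |g(x)|^2\le\sum_{y'\in\cB\setminus\{x\}}|V_{y'}+i|\,|\psi_\cB(y')|\,|g(y')| .
  \]
  The vector $\psi_\cB$ is not random, $\|\chi_\cB\psi_\cB\|^2\le Cm$ and
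  $\Ex\|\chi_\cB g\|^2\le Cm$.  By H\"older's inequality and (A1),
  \[
    \Ex\big[|\psi_{\{x\}}(x)|^2\,1_{\mathcal F}\big]
    \le Cm\,\mathbb P(\mathcal F)^{1/4}.
  \]
  Choosing $R$ large proves (\ref{eq:onesite}).  The same holds at $y$.

  \medskip\noindent\emph{Two sites.}
  Now fix all the potential except $v=\mathrm{diag}(v_1,v_2)$, where $v_1=V_x$
  and $v_2=V_y$.  The vector $\Psi=(\psi(x),\psi(y))$ solves $(Q+v)\Psi=a$.
  Here the Schur complement $Q$ is symmetric, $\im Q\le0$, and neither $Q$ nor
  $a\in\mathbb C^2$ depends on $v$.  Let $\Psi^\circ=(Q-i)^{-1}a$ be the
  restriction of $\psi_{\{x,y\}}$.  We may assume $\eps\le1$ and, by symmetry,
  $|a_1|\ge|a_2|$.

  Let $\mathcal E$ be the event
  $|\im\overline{\psi(y)}\psi(x)|>\eps|\Psi|^2$.  On $\mathcal E$ the real
  matrix with columns $\re\Psi$ and $\im\Psi$ has smallest singular value at
  least $\eps|\Psi|$.  So $|L\Psi|\ge\eps\|L\|\,|\Psi|$ for every real matrix
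  $L$.  We apply this first to $L=(-\im Q)^{1/2}$, for which
  $|L\Psi|^2\le|a|\,|\Psi|$, and then to $L=\re Q+v$.  The result is
  \begin{equation}
    \label{eq:double}
    \|Q+v\|\,|\Psi|\le3\eps^{-3}|a|\qquad\text{on }\mathcal E .
  \end{equation}

  Let $\zeta>0$.  If $\|Q+v\|\ge\zeta$, then (\ref{eq:double}) and
  $|a|\le(\|Q+v\|+\|v\|+1)|\Psi^\circ|$ give
  $|\Psi|\le C_{\eps,\zeta}(1+\|v\|)|\Psi^\circ|$.  If $\|Q+v\|<\zeta$, then
  $v_2$ lies in a fixed interval of length $2\zeta$.  Moreover, the first row of
  $Q+v$ does not involve $v_2$, so $|a_1|\le\|Q+v\|\,|\Psi(v_1,v_2')|$ for every
  $v_2'$.  By (\ref{eq:double}), $|\Psi(v_1,v_2)|\le5\eps^{-3}|\Psi(v_1,v_2')|$
  on $\mathcal E$.  Averaging over $v_2'$ and $v$, we find
  \[
    \Ex_{x,y}\big[|\Psi|^2\,1_{\mathcal E}\big]
    \le C\eps^{-6}\zeta\,\Ex_{x,y}|\Psi|^2+C_{\eps,\zeta}|\Psi^\circ|^2 .
  \]
  With $\zeta$ small this yields
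  $\Ex|\im\overline{\psi(y)}\psi(x)|\le2\eps m+C_\eps\Ex|\Psi^\circ|^2$.  By
  (\ref{eq:absorb}), the last average is at most
  $C\,\Ex(|\psi_{\{x\}}(x)|^2+|\psi_{\{y\}}(y)|^2)$.  We finish by applying
  (\ref{eq:onesite}) with $\eps'$ small in terms of $\eps$.
\end{proof}

\subsection{The front}

From now on we suppose that (\ref{eq:goal}) fails.  Thus
$N(T_0,\delta T_0)>T_0^{-\alpha}$ along a sequence $T_0\to\infty$, with $n$
depending on $T_0$.  The symbol $o(1)$ refers to this sequence, all other
parameters being fixed, and $T_0$ is always taken large.  Constants may depend
on $p$, $d$, $\delta$ and $\alpha$.  We first choose a time and a speed at which
$N$ is well behaved, in the manner of P\'olya peaks \cite{DS}.  Put
\[
  \Theta=2(\alpha+2)/\delta,\qquad\beta=4\alpha+24\Theta+4,\qquad
  \theta=\Theta\log T_0 .
\]

\begin{lemma}
  \label{lem:peak}
  There exist $T\in[T_0^{3/4},T_0]$ and $u\in[\delta/2,6]$ such that, with
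  $w=T/\theta$ and $N_*=N(T,uT)$, we have $N_*\ge T_0^{-\alpha-6\Theta}$ and
  \begin{equation}
    \label{eq:peak}
    N(t,ut+rw)\le N_*\,(T/t)^\beta e^{-rT/t}
  \end{equation}
  whenever $T_0^{1/2}\le t\le T$ and $ut+rw\ge0$.
\end{lemma}

\begin{proof}
  Consider $\Phi(t,b)=t^\beta e^{\theta b/t}N(t,b)$ for
  $T_0^{1/2}\le t\le T_0$ and $b\ge0$.  We have
  $\Phi(T_0,\delta T_0)\ge T_0^{\beta-\alpha}e^{\theta\delta}$.  By
  (\ref{eq:trivial}), $\Phi\le t^\beta e^{-b/2}\le1$ for $b\ge6t$.  So the
  maximum is attained at a point $(T,uT)$ with $u\le6$, and
  \[
    T_0^{\beta-\alpha}e^{\theta\delta}\le T^\beta e^{\theta u}N_*
    \le4T^{\beta+1}e^{\theta u}.
  \]
  The lower bounds on $T$, $u$ and $N_*$ follow from this and the choice of
  $\Theta$ and $\beta$.  Inequality (\ref{eq:peak}) says that the point is a
  maximum.
\end{proof}

The length $w$ is the width of the front.  Note that $T/w\to\infty$ and that
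$w/T_0^{2/3}\to\infty$.  For the short times not covered by (\ref{eq:peak}) we
have, by (\ref{eq:trivial}),
\begin{equation}
  \label{eq:short}
  N(t,b)\le e^{-T_0^{2/3}}\qquad\text{if } t\le T_0^{1/2},\ b\ge T_0^{2/3},
\end{equation}
which is smaller than $N_*$ by more than any power of $T_0$.  Define
\begin{gather*}
  \Xi(t,r)=\chi_{>ut+rw}\,U(t)\,\chi_{\le0},\qquad
  F(t,r)=\|\Xi(t,r)\|_2^2/N_*,\\
  \tau(S,r)^2=\sup_{0\le s\le S}N(s,us+rw-1)/N_* .
\end{gather*}
By (\ref{eq:crossing}) and (\ref{eq:peak}), $F(T,0)=1+o(1)$.  For fixed $r>0$
and $S\le T$,
\begin{equation}
  \label{eq:tau}
  \tau(S,r)^2\le\sup_{y\ge T/S}y^\beta e^{-ry/2}+o(1).
\end{equation}
In particular $\tau(S,r)=o(1)$ when $S$ is a fixed multiple of $w$.

The next lemma shows that if $F$ hardly decreases, then almost nothing falls
behind the front.

\begin{lemma}
  \label{lem:persist}
  Let $r'>0$ and $F'=F(t+S,r+r')$.  For $0\le s\le S$,
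  \[
    \|\chi_{\le u(t+s)+rw}\,U(s)\,\Xi(t,r)\|_2^2
    \le\big(F(t,r)-F'+4\tau(S,r')\sqrt{F'}\,\big)N_* .
  \]
\end{lemma}

\begin{proof}
  In $\Xi(t+S,r+r')$ insert $\chi_{>ut+rw}$ at time $t$ and
  $\chi_{>u(t+s)+rw}$ at time $t+s$.  By (\ref{eq:crossing}), each insertion
  changes the operator by at most $\tau(S,r')N_*^{1/2}$ in the norm
  $\|\cdot\|_2$.  Hence
  \[
    \|\chi_{>u(t+s)+rw}\,U(s)\,\Xi(t,r)\|_2
    \ge\big(\sqrt{F'}-2\tau(S,r')\big)N_*^{1/2}.
  \]
  The squares of this norm and of the norm in the statement add up to
  $F(t,r)N_*$.
\end{proof}

We also need the front to be independent of the potential ahead of it.

\begin{lemma}
  \label{lem:decouple}
  Fix $K\ge1$, $M\ge\beta+1$ and $r<M$.  For $T/K\le t\le T$ there is a
  contraction $\tilde\Xi(t,r)$ whose range is supported in $\{X\le ut+Mw\}$,
  which does not depend on the potential in $\{X>ut+2Mw\}$, and which satisfies
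  \[
    \|\Xi(t,r)-\tilde\Xi(t,r)\|_2\le Ce^{-M/2}N_*^{1/2}.
  \]
\end{lemma}

\begin{proof}
  Let $\tilde U$ be the evolution with the potential set to zero in
  $\{X>ut+2Mw\}$, and put
  \[
    \tilde\Xi(t,r)=\chi_{\le ut+Mw}\,\chi_{>ut+rw}\,\tilde U(t)\,\chi_{\le0}.
  \]
  Let $\varphi(X)$ equal $1$ up to $ut+Mw$ and $0$ from $ut+2Mw$ on, and be
  linear in between.  Then
  \[
    \varphi U(t)-\tilde U(t)\varphi
    =i\int_0^t\tilde U(t-s)[\Delta,\varphi]U(s)\ud s .
  \]
  The commutator has norm at most $2/Mw$ and acts only on $\{X>ut+Mw-1\}$.
  Since $y^\beta e^{-qy}\le e^{-q}$ for $y\ge1$ and $q\ge\beta$, inequality
  (\ref{eq:peak}) gives
  \[
    N(s,ut+Mw-2)\le N_*\,e^{1-M-u(t-s)/w},\qquad T_0^{1/2}\le s\le t .
  \]
  Using (\ref{eq:short}) for smaller $s$ and integrating, we get
  $\|(\varphi U(t)-\tilde U(t))\chi_{\le0}\|_2\le Ce^{-M/2}N_*^{1/2}$.  The same
  inequality at $s=t$ shows that the part of $\Xi(t,r)$ beyond $ut+Mw$ obeys
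  the same bound.
\end{proof}

\subsection{Backscattering}

\begin{proof}[Proof of (\ref{eq:goal})]
  We choose, in this order, a small $\kappa>0$, a large $K$, a large $M$ and a
  large $T_0$.  The letter $\epsilon$ stands for quantities which, for fixed
  $\kappa$, can be made arbitrarily small by these choices of $K$, $M$ and
  $T_0$.  Constants $C_K$ may depend on $\kappa$ and $K$ but not on $M$.  We set
  \[
    t_1=(1-3/K)T,\qquad\eta=\frac{\kappa}{Mw},\qquad
    \cP=\{ut_1+2Mw<X\le ut_1+3Mw\}.
  \]

  \medskip\noindent\emph{The incoming front.}
  Let $\xi=\tilde\Xi(t_1,-K^{-1/2})$.  It is supported to the left of $\cP^+$
  and does not depend on the potential in $\cP$.  By (\ref{eq:peak}) and
  (\ref{eq:tau}),
  \[
    F(t_1,-K^{-1/2})\le1+\epsilon,\qquad\tau(3T/K,K^{-1/2})\le\epsilon .
  \]
  Since $F(T,0)=1+o(1)$, Lemmas~\ref{lem:persist} and \ref{lem:decouple} give
  $|\,\|\xi\|_2^2-N_*|\le\epsilon N_*$ and
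  \begin{equation}
    \label{eq:behind}
    \|\chi_{\le u(t_1+s)-w}\,U(s)\xi\|_2^2\le\epsilon N_*,
    \qquad0\le s\le3T/K .
  \end{equation}
  We also have $F(t_1,K/4)\le\epsilon$ and $\tau(M^2w,K/4)=o(1)$.  Splitting
  $\xi$ at $X=ut_1+Kw/4$, we deduce
  \begin{equation}
    \label{eq:ahead}
    \|\chi_{>u(t_1+s)+Kw/2}\,U(s)\xi\|_2^2\le\epsilon N_*,
    \qquad0\le s\le M^2w .
  \end{equation}

  \medskip\noindent\emph{The front is scattered.}
  By (\ref{eq:behind}), the front is beyond $\cP^+$, up to $\epsilon N_*$, for
  $4Mw/u\le s\le3T/K$.  Moreover $\eta T/K\to\infty$.  So for
  $\kappa\le\delta/100$, and for every layer $\{X=k\}$ of $\cP$,
  \begin{equation}
    \label{eq:fluxmass}
    \eta\int_0^\infty e^{-2\eta s}\|\chi_{>k}U(s)\xi\|_2^2\ud s\ge\frac{N_*}4,
    \qquad
    \int_0^\infty e^{-2\eta s}\|\chi_\cP U(s)\xi\|_2^2\ud s\le CMwN_* .
  \end{equation}
  Here $C$ is independent of $\kappa$, provided $\epsilon\le\kappa$.

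  Let $f$ be a column of $\xi$ and $\psi=G(E+i\eta)f$.  Taking the imaginary
  part of $\langle\chi_{>k}\psi,(H-E-i\eta)\psi\rangle=0$ gives
  \[
    \eta\|\chi_{>k}\psi\|^2=\sum_{x:\,X=k}\im\overline{\psi(x+e_1)}\psi(x),
  \]
  where $e_1$ is the unit vector along $X$.  We apply Lemma~\ref{lem:current}
  to each term.  We then sum over the columns and over the layers at distance at
  least $3$ from the complement of $\cP$, and integrate over $E$.  By
  (\ref{eq:plancherel}) and (\ref{eq:fluxmass}),
  \[
    \tfrac18MwN_*\le C\eps MwN_*
    +C_\eps\eta\int_0^\infty e^{-2\eta\sigma}\cR(\sigma)\ud\sigma,
    \qquad\cR(\sigma)=\sum_{x\in\cP}\|D_x(\sigma)\xi\|_2^2 .
  \]
  Fixing a small $\eps$, we obtain a $c_0>0$, independent of $\kappa$, $K$ and
  $M$, with
  \[
    2\eta\int_0^\infty e^{-2\eta\sigma}\cR(\sigma)\ud\sigma\ge c_0MwN_* .
  \]

  By Lemma~\ref{lem:resample}, $\cR(\sigma)\le C(1+\sigma)N_*$.  The ranges
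  $\sigma\le7Mw/u$ and $\sigma\ge Mw/\kappa^2$ therefore contribute at most
  $C(\kappa+\kappa^{-2}e^{-2/\kappa})MwN_*$.  We fix $\kappa$ so that this is
  less than $c_0MwN_*/2$.  The weight $e^{-2\eta\sigma}$ varies by less than a
  factor of two over an interval of length $w$.  So there is an interval
  $I=[\sigma_0,\sigma_0+w]$ with $7Mw/u\le\sigma_0\le Mw/\kappa^2$ and
  \begin{equation}
    \label{eq:rate}
    \int_I\cR(\sigma)\ud\sigma\ge\tfrac14c_0Mw^2N_* .
  \end{equation}

  \medskip\noindent\emph{The outgoing front.}
  Put $r_2=-K-1$ and $S=M^2w$.  For $T/K\le t\le2T/K$, (\ref{eq:peak}) gives
  $F(t,r_2-1)\le C_K$.  This range of $t$ contains an unbounded number of
  consecutive steps of length $S$.  So for one of them, $[t_2,t_2+S]$, we have
  $F(t_2,r_2)-F(t_2+S,r_2)\le o(1)$.  By the convexity of $N$ in $b$,
  \[
    F(t_2+S,r_2)-F(t_2+S,r_2+e^{-M})\le C_Ke^{-M}.
  \]
  Write $\Xi_2=\Xi(t_2,r_2)$.  Lemma~\ref{lem:persist} with $r'=e^{-M}$ now
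  yields
  \begin{equation}
    \label{eq:second}
    \|\chi_{\le u(t_2+\sigma)+r_2w}\,U(\sigma)\Xi_2\|_2^2\le C_Ke^{-M}N_*,
    \qquad0\le\sigma\le S .
  \end{equation}

  Define
  \[
    b=\lfloor u(t_1+\sigma_0)+Kw\rfloor,\qquad
    b'=b+\lfloor ut_2+r_2w\rfloor,\qquad
    Z_0=\chi_{>b'}U(t_2)\chi_{\le b}.
  \]
  The transpose $Z_0^T$ is the mirror image of $\Xi_2$ under
  $X\mapsto b'+1-X$, and this reflection preserves the law of $H$.  Let $Z^T$
  be the mirror image of $\tilde\Xi(t_2,r_2)$.  Since $u\sigma_0\ge7Mw$, the
  contraction $Z$ does not depend on the potential in $\cP$, and the range of
  $Z^T$ lies at distance at least $Mw$ from $\cP^+$.  Also
  \begin{equation}
    \label{eq:Z}
    \|Z-Z_0\|_2\le Ce^{-M/2}N_*^{1/2},\qquad\|Z\|_2^2\le C_KN_* .
  \end{equation}

  Let $\sigma\in I$.  By (\ref{eq:ahead}), $U(\sigma)\xi$ lies in $\{X\le b\}$
  up to $\epsilon N_*$.  By (\ref{eq:behind}), $U(\sigma+t_2)\xi$ lies in
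  $\{X>b'\}$ up to $\epsilon N_*$.  Hence
  $\|ZU(\sigma)\xi\|_2^2\ge(1-\epsilon)N_*$.  For $B=(1-Z^*Z)^{1/2}$ this means
  that $\|BU(\sigma)\xi\|_2^2\le\epsilon N_*$, and Lemma~\ref{lem:resample}
  gives
  \[
    \cR(\sigma)-\sum_{x\in\cP}\|ZD_x(\sigma)\xi\|_2^2
    =\sum_{x\in\cP}\|BD_x(\sigma)\xi\|_2^2
    \le C\kappa^{-2}Mw\sqrt\epsilon\,N_* .
  \]
  We fix $K$ so large that the right side is below $c_0MwN_*/8$ for all large
  $M$ and $T_0$.  On $I$ we have $e^{-2\eta\sigma}\ge e^{-4/\kappa}$.  So
  (\ref{eq:rate}) implies
  \begin{equation}
    \label{eq:forward}
    \cI(Z,\xi)\ge\tfrac18c_0e^{-4/\kappa}Mw^2N_* .
  \end{equation}

  \medskip\noindent\emph{The reversed front is not reflected.}
  By (\ref{eq:peak}),
  \[
    \|\chi_{>u(t_2+\sigma)+r_2w}\,\Xi_2\|_2^2
    =F(t_2,r_2+u\sigma/w)\,N_*\le C_Ke^{-u\sigma/w}N_* .
  \]
  We insert this projection and its complement after the first factor of
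  $\Xi_2^TU(\sigma)\Xi_2$ and use (\ref{eq:second}).  After reflection, and with
  (\ref{eq:Z}), the result is
  \[
    \|ZU(\sigma)Z^T\|_2\le C_Ke^{-\delta M/24}N_*^{1/2},
    \qquad Mw/6\le\sigma\le S .
  \]
  At earlier times the reversed front has not reached $\cP^+$.  By
  (\ref{eq:speed}),
  \[
    \|\chi_{\cP^+}U(s)Z^T\|_2\le e^{-Mw/2}\|Z\|_2,\qquad0\le s\le Mw/6 .
  \]
  Thus, when Lemma~\ref{lem:resample} is applied to the pair $Z$, $Z^T$, one of
  the two norms on its right side is exponentially small for every
  $\sigma\le S$.  Both are always at most $\|Z\|_2$.  For $\sigma>S$ we use
  $e^{-\eta\sigma}\le e^{-\kappa M}$.  Since $\kappa\le\delta/24$, we obtain
  \[
    \cI(Z,Z^T)\le C_Ke^{-\kappa M}M^2w^2N_* .
  \]
  Lemma~\ref{lem:resample} also gives $\cI(\xi^T,\xi)\le C_KM^2w^2N_*$.  By
  Lemma~\ref{lem:reciprocity},
  \[
    \cI(Z,\xi)\le C_Ke^{-\kappa M/2}M^2w^2N_* .
  \]
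  For large $M$ this contradicts (\ref{eq:forward}).  The proof of
  (\ref{eq:goal}), and with it of both theorems, is complete.
\end{proof}

\section{Conclusions}

For a Gaussian potential of any strength on $\Z^2$, the averaged propagator
decays faster than any power of time and distance.  The density of states is
consequently smooth on the whole real line.  The decay comes from the norm of a
subunitary evolution, so no expansion has to converge absolutely and the
coupling need not be large.

The dynamical input, that the particle has zero speed outside an event of
superpolynomially small probability, holds in every dimension.  Its proof gives
no rate at which the speed tends to zero, and so does not improve on the
ballistic value of the transport exponent.

Two cases remain open.  For $d\ge3$ the sum of the squared shifts grows like a
power of the time, and Theorem~\ref{thm:transport} does not compensate for it.
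We prove nothing about the density of states there.  Compactly supported
distributions are not covered either, since the contour shift uses the
analyticity of $p$ and Lemma~\ref{lem:current} uses its positivity.

\end{document}
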